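\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{rq}[theorem]{Remark/Question}
\def\bbz{\mathbb{Z}}
\def\bbq{\mathbb{Q}}
\def\bbr{\mathbb{R}}
\def\bbe{\mathbb{E}}
\def\calp{\mathcal{P}}
\def\calm{\mathcal{M}}
\def\e{\epsilon}

\begin{document}

\title{Explicit dimension expanders with optimal expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge2$ and $\e>0$ we find $\eta>0$ and, for every $n$, explicit
integer $n\times n$ matrices $T_1,\dots,T_k$ with the following property:
over every field $F$, each subspace $W$ of $F^n$ of dimension at most
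$\eta n$ satisfies $\dim(W+\sum_iT_iW)\ge(k-\e)\dim W$. The constant $k$ is
best possible. Over infinite fields, and over finite fields with more than
$3(k+3)n$ elements, we also give explicit matrices which expand subspaces of
all dimensions as well as generic matrices do. The analogue of this last
result for large subspaces over small fields remains open.
\end{abstract}

\maketitle

\section{Introduction}

In an expander graph every set of vertices which is not too large has many
neighbours. Replacing sets by subspaces, and permutations by linear maps,
leads to the following notion, due to Barak, Impagliazzo, Shpilka and
Wigderson.

\begin{definition}
Linear maps $T_1,\dots,T_k$ of $F^n$ form an \emph{$\e$-dimension expander}
if $\dim(W+\sum_iT_iW)\ge(1+\e)\dim W$ whenever $\dim W\le n/2$.
\end{definition}

Wigderson asked for explicit examples with $k$ and $\e$ independent of $n$.
Lubotzky and Zelmanov [LZ] gave them in characteristic zero and left positive
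characteristic open. Bourgain and Yehudayoff [Bo], [BY] then obtained them
over all fields, from monotone expanders. It remains to ask how much
expansion $k$ explicit maps can have.

The limits are known. Write $a=\dim W$ and $b=\dim(W+\sum_iT_iW)$. Over any
field, any $k$ maps have a subspace $W$ of any given dimension $a$ with
$b\le ka+1$ (Remark \ref{sharp}). Over an algebraically closed field,
Reineke [R] showed that generic maps satisfy
\begin{equation}\label{euler}
(ka-b)(n-b)\le a(b-a)
\end{equation}
for all $W$, and that no maps do better: if $a\le b\le n$ satisfy
\eqref{euler}, then every $k$-tuple sends some $a$-dimensional subspace into
a $b$-dimensional subspace containing it. Thus the largest $\e$ which can
serve for all $n$ is
\[
\e_k=\tfrac12\bigl(k+1-\sqrt{k^2-2k+5}\bigr).
\]
Jezernik and Reineke [JR] showed that random matrices over a finite field
achieve every $\e<\e_k$. Neither result gives explicit matrices.

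Our main theorem reaches the optimal factor for small subspaces, over all
fields at once.

\begin{theorem}\label{main}
Let $k\ge2$ and $\e>0$. There is $\eta>0$ such that for every $n$ there are
explicit $T_1,\dots,T_k\in M_n(\bbz)$ with the following property. For every
field $F$ and every subspace $W\le F^n$ with $\dim W\le\eta n$,
\[
\dim\Bigl(W+\sum_{i=1}^kT_iW\Bigr)\ge(k-\e)\dim W .
\]
\end{theorem}

When the field is not too small, we get the exact answer in all dimensions.

\begin{theorem}\label{exact}
Let $k\ge2$ and suppose $F^\times$ has an element $\gamma$ of order at least
$3(k+3)n$. Then there are explicit $T_1,\dots,T_k\in M_n(F)$ satisfying
\eqref{euler} for every subspace $W$. In particular they form an
$\e_k$-dimension expander.
\end{theorem}

This applies to every infinite field, and to every finite field with more
than $3(k+3)n$ elements. In characteristic zero one may take $\gamma=2$. So
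the theorem of [LZ] holds for every $k\ge2$ with the best constant. For large
subspaces over an arbitrary field we get the right exponent of $k$:

\begin{corollary}\label{cor}
For every $\e>0$, every $k\ge k(\e)$ and every $n$ there are explicit
$T_1,\dots,T_k\in M_n(\bbz)$ such that, over every field, every subspace $W$
satisfies
$\dim(W+\sum_iT_iW)\ge\min\{k^{1-\e}\dim W,\ (1-\e)n\}$.
\end{corollary}

Here ``explicit'' means that, for fixed $k$ and $\e$ (and given $\gamma$ in
Theorem \ref{exact}), a deterministic algorithm writes down the matrices in
time polynomial in $n$. The algorithm for Theorem \ref{main} uses a finite
list of elements of $SL_2(\bbq)$ which depends only on $k$ and $\e$. The
existence of this list is quoted from [BIS], and we compute neither the list
nor $\eta$.

The closest earlier work is that of Guruswami, Resch and Xing [GRX], which
builds on Forbes and Guruswami [FG]. For large $k$ they obtain the factor
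$(1-\e)k$, on subspaces of dimension up to about $n/k$, over finite fields of
size $\Omega(n)$. Over fields of size $n^{\delta}$ they obtain the factor
$\Omega(\delta k)$. Over a fixed finite field, as far as we know, no explicit
construction had a factor proportional to $k$; see [GXY] for an approach
through function fields and [JMRW] for amplification of [BY]. There are
recent constructions of subspace designs over small fields [GGH], [GRSZ],
[CDG], but they do not treat the case which matters here, that of boundedly
many subspaces tested against subspaces of dimension proportional to $n$.

Both theorems use the interpolation maps of \S2. With many interpolation
points these maps give Theorem \ref{exact}. Over a small field we have only
boundedly many points, so we take a direct sum of many bounded blocks and
restrict it to a subspace of small codimension. In \S3 we choose this
subspace so that each of its small subspaces has a large projection to the
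average block. In \S4 we show that a minimal subspace which fails to expand
has a very small projection to the average block. The two facts are combined
in \S5.

Several ingredients are borrowed. The folded Wronskian argument is that of
Guruswami and Kopparty [GK]. Lemma \ref{wr} is a refined form of it, close to
the one in [BCDZ] and analogous to the Pl\"ucker formula as used in [EH]. The
use of monotone maps on leading monomials comes from [DS] and [DW], and the
division into heavy and light parts is modelled on [CRVW]. Encoding a
syndrome is Spielman's device [Sp]. Playing an outer code against inner
blocks on a minimal counterexample is in the spirit of [GGH], and revealing
evaluation points step by step is familiar from [GZ].

We write $[m]=\{0,\dots,m-1\}$, and $X[x]_{<b}$ for the polynomials of degree
less than $b$ with coefficients in $X$. We often use the fact that if a
square matrix of polynomials has corank $c$ at $x=\alpha$, then
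$(x-\alpha)^c$ divides its determinant.

\section{Interpolation maps and a proof of Theorem \ref{exact}}

Let $J=\{*,\infty,0,1,\dots,k\}$ and $q=|J|=k+3$. Take disjoint sets
$A_j\subset F$, $j\in J$, with $|A_j|=t$ for $j\ne*$ and $|A_*|=p\ge t$. Put
\[
P_j=\prod_{\alpha\in A_j}(x-\alpha),\qquad \calp=F[x]_{<p+t},\qquad
K_j=\{f\in\calp: f|_{A_j}=0\}.
\]
Let $Y=K_*$, identified with $F^t$ by the basis $x^iP_*$. For $j\ne*$ we have
$\calp=Y\oplus K_j$. Let $\pi_j:\calp\to Y$ be the projection along $K_j$.
For $w\in Y$ and $z\in F[x]_{<p-t}=F^{p-t}$ put
\[
\iota(w,z)=P_\infty\cdot(f_w+P_0z),
\]
where $f_w$ is the polynomial of degree less than $t$ such that
$P_\infty f_w$ agrees with $w$ on $A_0$. Then $\pi_0\iota(w,z)=w$, and
$\iota:F^t\oplus F^{p-t}\to K_\infty$ is an isomorphism. All these maps come
from Lagrange interpolation. Their matrices therefore have entries in the
ring generated by the points and the inverses of their differences.

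\begin{lemma}\label{star}
Let $\widehat W\le K_\infty$ and $V\le Y$ satisfy $\pi_i\widehat W\le V$ for
$0\le i\le k$, and let $U=\widehat W\oplus V$. Then $U\cap K_*=V$, and
$\dim(U\cap K_j)\ge\dim\widehat W$ for $j\ne*$. The same holds when $\calp$,
$K_j$, $\pi_j$ are replaced by direct sums of such spaces and maps.
\end{lemma}

\begin{proof}
We have $K_\infty\cap Y=0$ and $\pi_\infty\widehat W=0$. So for each $j\ne*$
the map $f\mapsto f-\pi_jf$ embeds $\widehat W$ in $U\cap K_j$.
\end{proof}

For the rest of this section let $p=t=n$ and
$A_j=\{\gamma^{c_j+i}:i\in[n]\}$, where $c_j$ runs over
$0,3n,\dots,3(q-1)n$.

\begin{lemma}\label{wr}
If $U\le\calp$ has dimension $u$ and $a_j=\dim(U\cap K_j)$, then
\[
\sum_{j\in J}a_j(n-u+a_j)\le u(2n-u).
\]
\end{lemma}

\begin{proof}
For a basis $(f_l)$ of $U$ let $D(x)=\det(f_l(\gamma^ix))_{i,l\in[u]}$. A
change of basis multiplies $D$ by a nonzero constant. Choose a basis with
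distinct orders of vanishing at $0$. The lowest coefficient of $D$ is then a
nonzero multiple of a Vandermonde determinant, so $D\ne0$, and
$x^{u(u-1)/2}$ divides $D$. A basis with distinct degrees shows that
$\deg D\le2nu-u(u+1)/2$. Hence $D$ has at most $u(2n-u)$ nonzero roots,
counted with multiplicity.

Fix $j$ and put $e=u-a_j\le\min(u,n)$. For $s\in\bbz$ let $o(s)$ be the
number of integers in $[s,s+u)\cap[c_j,c_j+n)$. At $x=\gamma^s$, the
corresponding $o(s)$ rows vanish on $U\cap K_j$ and so have rank at most $e$.
The matrix thus has corank at least $o(s)-e$. For $1\le i\le\min(u,n)$
exactly $n+u-2i+1$ integers $s$ have $o(s)\ge i$. The number of roots
obtained from $j$ is therefore at least
\[
\sum_{i=e+1}^{\min(u,n)}(n+u-2i+1)=(u-e)(n-e)=a_j(n-u+a_j).
\]
These $s$ lie in $(c_j-2n,c_j+n)$. Since $\gamma$ has order at least $3qn$,
all the points $\gamma^s$ used, for all $j$, are distinct.
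\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Let $T_i=\pi_i\iota$ for $1\le i\le k$. Apply Lemma \ref{star} to
$\widehat W=\iota W$ and $V=W+\sum_iT_iW$. We get $u=a+b$, $a_*=b$, and
$a_j\ge a$ for the other $k+2$ indices. The function $y(n-u+y)$ increases for
$y\ge\max(0,u-n)$, and $a$ lies in this range. So Lemma \ref{wr} gives
\[
b(n-a)+(k+2)a(n-b)\le(a+b)(2n-a-b),
\]
which is \eqref{euler}. Now let $0<a\le n/2$ and $b=(1+y)a$. If $y<1$, then
\eqref{euler} gives $(k-1-y)(1-y)\le y$, whence $y\ge\e_k$. As $\e_k<1$, this
bound holds in all cases.
\end{proof}

\section{Monotone maps and codes}

To treat all fields together we work over the ring
\[
R=\bbz[\xi]\Big/\Bigl(1+\xi\prod_{i=1}^Q(\xi^i-1)\Bigr),
\]
where $Q$ is a large constant. It is a free $\bbz$-module of finite rank. The
elements $\xi$ and $\xi^i-\xi^j$, $0\le i<j\le Q$, are units in it. A
\emph{specialization} is a ring homomorphism from $R$ to a field $F$. It
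sends $\xi$ to an element $\gamma$ of order greater than $Q$, and it turns
matrices over $R$ into matrices over $F$.

The aim of this section is the following statement. The essential point is
that $\delta$ does not depend on $L$.

\begin{proposition}\label{code}
Let $\theta=1/\kappa$ with $\kappa\ge2$ an integer. There is $\delta>0$ such
that for every $L\ge1$ there are $\eta>0$, $N_0$ and $Q_0$ with the following
property. For $Q\ge Q_0$ and every multiple $N$ of $N_0$ there is an explicit
linear map $\Psi:(R^N)^L\to(R^{\theta N})^L$ such that, under every
specialization, every $W\le(F^N)^L$ with $\dim W\le\eta N$ satisfies
\[
\frac1L\sum_{j\in[L]}\dim\{(w_j,(\Psi w)_j):w\in W\}\ge\delta\dim W .
\]
\end{proposition}

Let $\pi$ be the unitary representation of $SL_2(\bbr)$ on $L^2(\bbr)$ given
by $\pi(g)f=((g^{-1})')^{1/2}\,f\circ g^{-1}$, with $g$ acting by M\"obius
transformations. This is the quasi-regular representation on the projective
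line. We use the restricted spectral gap of Bourgain and Yehudayoff [BY], in
the form given by Boutonnet, Ioana and Salehi Golsefidy. What follows is
[BIS, Corollary C] for $\Gamma=SL_2(\bbq)$, with $B$ the whole projective
line.

\begin{theorem*}
Every neighbourhood of $1$ in $SL_2(\bbr)$ contains a finite set
$\Sigma\subset SL_2(\bbq)$ such that the operator
$\frac1{2|\Sigma|}\sum_{g\in\Sigma}(\pi(g)+\pi(g^{-1}))$ has norm at most
$\frac12$ on the orthogonal complement of some finite dimensional subspace.
\end{theorem*}

\begin{lemma}\label{mix}
For every $\lambda>0$ there are $D$ and $\eta>0$ such that for every $m$
there are explicit strictly increasing maps $\psi_i:[m]\to[12m]$, $i\in[D]$,
with
\[
\frac1{D^2}\sum_{i,i'}|\psi_i(Z)\cap\psi_{i'}(Z')|\le\lambda\sqrt{|Z||Z'|}
\]
for all $Z,Z'\subset[m]$ of size at most $\eta m$.
\end{lemma}

\begin{proof}
Choose $\ell$ with $32\cdot4^{-\ell}\le\lambda$. Take $\Sigma$ so close to
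$1$ that every product $g$ of $\ell$ elements of $\Sigma^{\pm1}$ maps $[0,1]$
into $(-1,2)$, with $\frac12\le g'\le2$ on $[0,1]$. List these products, with
multiplicity, as $g_i$, $i\in[D]$. The operator $P=\frac1D\sum_i\pi(g_i)$ is
the $\ell$-th power of the operator in the theorem. It is therefore the sum
of an operator of norm at most $2^{-\ell}$ and an operator of finite rank.
For fixed $f\in L^2$ we have
$|\langle1_I,f\rangle|\le|I|^{1/2}\|f1_I\|=o(|I|^{1/2})$ as $|I|\to0$. So
there is $\eta>0$ such that $\|P1_I\|^2\le4\cdot4^{-\ell}|I|$ for all
$I\subset[0,1]$ of measure at most $\eta$.

Put $\psi_i(z)=\lceil4m(g_i(z/m)+1)\rceil$. The map $y\mapsto4m(g_i(y)+1)$
sends $[\frac zm,\frac{z+1}m)$ onto a subinterval of $(0,12m)$ of length at
least $2$, which contains $[\psi_i(z),\psi_i(z)+1)$. Hence $\psi_i$ is
strictly increasing with values in $[12m]$. Let
$I=\bigcup_{z\in Z}[\frac zm,\frac{z+1}m)$. Since
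$1_{g_iI}\le\sqrt2\,\pi(g_i)1_I$,
\[
\Bigl\|\frac1D\sum_i1_{\psi_i(Z)}\Bigr\|_{\ell^2}^2
\le4m\Bigl\|\frac1D\sum_i1_{g_iI}\Bigr\|^2\le8m\|P1_I\|^2\le\lambda|Z| .
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Order the monomials $x^ue_z$ of $F^m[x]$ lexicographically by $(u,z)$. The
\emph{leading monomial} of a nonzero polynomial is the smallest one occurring
in it. A finite dimensional subspace $W$ has exactly $\dim W$ leading
monomials. Let $r_z(W)$ be the number of them of the form $x^ue_z$.

\begin{lemma}\label{light}
Let $1\le r\le t$ and $B\le Lt$, and let $\gamma$ have order at least $Lt$.
For $j\in[L]$ let $E_j(f)=(f(\gamma^{jt+i}))_{i\in[t]}$. Then every
$W\le F^m[x]_{<B}$ satisfies
\[
\sum_{j\in[L]}\dim E_jW\ge\Bigl(L-\frac B{t-r+1}\Bigr)\rho,\qquad
\rho=\sum_z\min(r_z(W),r).
\]
\end{lemma}

\begin{proof}
For each $z$ choose $\min(r_z(W),r)$ leading monomials $x^ue_z$, and for each
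of them an element $f_{u,z}\in W$ in which it is leading, with coefficient
$1$. Form a $\rho\times\rho$ matrix with these columns $(u,z)$ and with rows
$(i,z')$, $0\le i<\min(r_{z'}(W),r)$. Its entries are the $z'$-coordinates of
the $f_{u,z}(\gamma^ix)$. Divide column $(u,z)$ by $x^u$ and set $x=0$. The
result is block triangular with respect to $z$, and its diagonal blocks are
invertible Vandermonde matrices $(\gamma^{iu})$. So the determinant of our
matrix is a nonzero polynomial, of degree at most $\rho B$.

At each of the points $x=\gamma^{jt+i}$, $0\le i\le t-r$, the matrix has rank
at most $\dim E_jW$. Counting roots gives
$(t-r+1)\sum_j(\rho-\dim E_jW)\le\rho B$.
\end{proof}

\begin{lemma}\label{good}
Let $\theta=1/\kappa$ with $\kappa\ge2$ an integer, and let $L\ge1$. There
are $\eta>0$, $N_0$ and $Q_0$ such that for $Q\ge Q_0$ and every multiple $N$
of $N_0$ there is an explicit $\Gamma\in GL_{NL}(R)$ with the following
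property. Under any specialization, let $C\le(F^N)^L$ be spanned by the first
$(1-\theta)NL$ columns of $\Gamma$. Then every $W\le C$ with
$\dim W\le\eta N$ satisfies
\[
\frac1L\sum_{j\in[L]}\dim\{w_j:w\in W\}\ge\frac{\theta^2}{192}\dim W.
\]
\end{lemma}

\begin{proof}
Let $\Lambda=24\kappa$. Take $D$, $\eta_0$ and the maps $\psi_i$ from Lemma
\ref{mix} with $\lambda=1/(4\kappa L\Lambda^2)$. Put
\[
r=D^\Lambda,\qquad t=4\kappa r,\qquad B=(4\kappa-2)Lr=(1-\tfrac\theta2)Lt,
\]
and let $N_0=\Lambda t$, $N=N_0m$, $Q_0=Lt$, $\eta=\eta_0/N_0$. We identify
$(R^m[x]_{<Lt})^\Lambda$ with $(R^N)^L$ by letting the $j$-th block consist
of the values at $\xi^{jt+i}$, $i\in[t]$. This is an isomorphism over $R$.

For $s\in[\Lambda]$ let $i_s(u)$ be the $s$-th digit of $u$ in base $D$. If
$u$ is uniform in $[B]$, these $\Lambda$ digits are independent and uniform.
Define linear maps
\[
\Delta_s:R^m[x]_{<B}\to R^{12m}[x]_{<B},\qquad
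\Delta_s(x^ue_z)=x^ue_{\psi_{i_s(u)}(z)} .
\]
Each $\Delta_s$ is strictly increasing on monomials. Consider the tuples
$(f_s)$ such that
\begin{equation}\label{check}
\deg f_s<B\ \text{ for all } s,\qquad \sum_s\Delta_sf_s=0 .
\end{equation}
Sort the $\Lambda Bm$ monomials of degree less than $B$ into at most $12Bm$
classes according to their images. In each class keep one monomial, and
replace each of the others by its difference with that one. Together with the
monomials of degree at least $B$ this gives a basis over $R$. The differences
satisfy \eqref{check}, and there are at least
$(\Lambda-12)Bm\ge(1-\theta)NL$ of them. Let the columns of $\Gamma$ be this
basis, with the differences first.

Now specialize, and let $W\le C$ have dimension $a\le\eta_0m$. Let
$W_s\le F^m[x]_{<B}$ be its $s$-th component, and put
\[
\rho_s=\sum_z\min(r_z(W_s),r),\qquad Z_s=\{z:r_z(W_s)>r\}.
\]
Let $H_s$ be the set of leading monomials $x^ue_z$ of $W_s$ with $z\in Z_s$.
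Then $|Z_s|\le a/r$ and $\dim W_s\le|H_s|+\rho_s$. For $s\ne s'$, Lemma
\ref{mix} gives
\[
|\Delta_sH_s\cap\Delta_{s'}H_{s'}|
\le\sum_{u\in[B]}|\psi_{i_s(u)}(Z_s)\cap\psi_{i_{s'}(u)}(Z_{s'})|
\le\frac{B\lambda a}r\le\frac a{\Lambda^2}.
\]
Every element of $\bigcup_s\Delta_sH_s$ is a leading monomial of
$\sum_s\Delta_sW_s$. So this space has dimension at least $\sum_s|H_s|-a/2$.
By \eqref{check}, $W$ lies in the kernel of the surjection
$\bigoplus_sW_s\to\sum_s\Delta_sW_s$. Hence
\[
a\le\sum_s\dim W_s-\sum_s|H_s|+\frac a2\le\sum_s\rho_s+\frac a2 ,
\]
and $\rho_s\ge a/(2\Lambda)$ for some $s$. Apply Lemma \ref{light} to this
$W_s$. Since $B/(t-r+1)\le(1-\theta/4)L$, the average of $\dim E_jW_s$ is at
least $\theta a/(8\Lambda)=\theta^2a/192$. Finally, $E_jW_s$ is a quotient of
the $j$-th projection of $W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{code}]
Let $\Gamma_1$ be given by Lemma \ref{good} for $\theta/2$ and block size
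$N$, and $\Gamma_2$ for $1/2$ and block size $\theta N$. Let $H$ consist of
the last $\theta NL/2$ rows of $\Gamma_1^{-1}$, and $G$ of the first
$\theta NL/2$ columns of $\Gamma_2$. Put $\Psi=GH$. Under any specialization
$\ker H$ is the first code, and $G$ is injective with image the second code.
One of $W\cap\ker H$ and $\Psi W$ has dimension at least $\frac12\dim W$.
Applying Lemma \ref{good} to it gives the claim with $\delta=\theta^2/1536$.
\end{proof}

\section{Moving the interpolation points}

We now bound the space of vector valued polynomials whose values at given
points lie in given subspaces. The bound holds on average over a family of
point sets whose size does not depend on the dimension.

\begin{proposition}\label{move}
Let $|J|=q$ and $0<\sigma<\sigma'\le q$. There are constants $c<1$ and $C$,
depending only on $q,\sigma,\sigma'$, for which the following holds. Let
$S\ge1$ and $M\ge2q^2S/(\sigma'-\sigma)$ be integers, and let
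$\alpha(s,j,\mu)$, for $s\in[S]$, $j\in J$, $\mu\in[M]$, be distinct elements
of a field $F$. Let $X$ be a finite dimensional $F$-space with subspaces
$X_j$ such that
\begin{equation}\label{stable}
\sum_{j\in J}\dim(Z\cap X_j)\le(q-\sigma')\dim Z\qquad\text{for all }Z\le X.
\end{equation}
For $\omega\in[M]^S$ let $h_\omega$ be the dimension of the space of
$\phi\in X[x]$ with $\deg\phi<\lfloor\sigma S\rfloor$ and
$\phi(\alpha(s,j,\omega_s))\in X_j$ for all $s,j$. Then the average of
$h_\omega$ over $\omega$ is at most $Cc^S\dim X$.
\end{proposition}

\begin{proof}
Choose $\omega_0,\omega_1,\dots$ uniformly, one at a time. Suppose those
before $\omega_s$ have been chosen, and let $A$ be the set of points used so
far, so that $|A|\le qS$. Let $\calm_b$ be the space of $\phi\in X[x]_{<b}$
satisfying the conditions at $A$. Put $h(b)=\dim\calm_b$, which is $0$ for
$b\le0$, and $\rho_b=h(b)-h(b-1)$. For $\alpha\notin A$, evaluation at
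$\alpha$ has kernel $(x-\alpha)\calm_{b-1}$ on $\calm_b$. Its image
$Z_b(\alpha)\le X$ therefore has dimension $\rho_b$.

Let $h'$ be the new function $h$ after the conditions at the points
$\alpha_j=\alpha(s,j,\omega_s)$ are added. The elements of $\calm_b$ which
vanish at all the $\alpha_j$ form $\prod_j(x-\alpha_j)\calm_{b-q}$, so
\begin{equation}\label{step}
h'(b)\le h(b-q)+\sum_j\dim(Z_b(\alpha_j)\cap X_j).
\end{equation}
Let $d_j$ be the minimum of $\dim(Z_b(\alpha)\cap X_j)$ over
$\alpha\in F\setminus A$. Applying \eqref{stable} to any one $Z_b(\alpha)$
gives $\sum_jd_j\le(q-\sigma')\rho_b$. We claim that, for each $j$,
\begin{equation}\label{dev}
\sum_{\alpha\notin A}\bigl(\dim(Z_b(\alpha)\cap X_j)-d_j\bigr)\le qS\rho_b .
\end{equation}
If $b>|A|$, then $\calm_b\supset\prod_{\beta\in A}(x-\beta)X$, so
$Z_b(\alpha)=X$ and all the terms vanish. Suppose $b\le|A|$. The evaluation
map $\calm_b\to X/X_j$ at $\alpha$ is given by a matrix of polynomials in
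$\alpha$ of degree less than $b$. For $\alpha\notin A$ its rank is
$\rho_b-\dim(Z_b(\alpha)\cap X_j)$. It thus has a nonzero minor of size
$\rho_b-d_j$. This minor has degree at most $b\rho_b$, and it vanishes at
$\alpha$ to order at least $\dim(Z_b(\alpha)\cap X_j)-d_j$. This proves
\eqref{dev}.

Put $\tau=(\sigma+\sigma')/2$. Averaging \eqref{step} over $\omega_s$ gives
\[
\bbe\,h'(b)\le h(b-q)+\Bigl(q-\sigma'+\frac{q^2S}M\Bigr)\rho_b
\le h(b-q)+(q-\tau)\bigl(h(b)-h(b-1)\bigr).
\]
Fix $0<y<1$. Then each step multiplies the expected value of
$\sum_bh(b)y^b$ by at most $y^q+(q-\tau)(1-y)$. The initial value of this sum
is $y(1-y)^{-2}\dim X$. After $S$ steps we get
\[
\bbe\,h_\omega\le\frac y{(1-y)^2}\,c(y)^S\dim X,\qquad
c(y)=y^{-\sigma}\bigl(y^q+(q-\tau)(1-y)\bigr).
\]
Since $c(1)=1$ and $c'(1)=\tau-\sigma>0$, we have $c(y)<1$ for $y$ slightly
less than $1$.
\end{proof}

\section{The construction and a proof of Theorem \ref{main}}

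\noindent{\bf 5.I. The constants.} We may assume $\e<1$. Let $J$ and $q=k+3$
be as in \S2, and put $\sigma'=2+\e/(k+1)$. Choose $\theta=1/\kappa$ with
$\sigma=2+3\theta<\sigma'$. Let $\delta$ be given by Proposition \ref{code},
and $c,C$ by Proposition \ref{move}. Choose a multiple $S$ of $\kappa^2$ with
\begin{equation}\label{S}
3S\cdot Cc^S\le\frac{\delta}{k+2}.
\end{equation}
Take $M$ as in Proposition \ref{move} and $L=M^S$. We index the $L$ blocks by
$\omega\in[M]^S$. Take $\eta,N_0,Q_0$ from Proposition \ref{code} for this
$L$. Finally put
\[
t=S,\qquad p=(1+\theta)^2S,\qquad Q=Q_0+qSM+p .
\]
Then $p+t\le\sigma S\le3S$.

\medskip
\noindent{\bf 5.II. The maps over $R$.} Let the $\alpha(s,j,\mu)$ be distinct
powers $\xi^i$ with $i<qSM$. For each $\omega$ let
$A_j(\omega)=\{\alpha(s,j,\omega_s):s\in[S]\}$, and enlarge $A_*(\omega)$ by
the $p-t$ next powers of $\xi$. The maps of \S2 for these sets are defined
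over $R$.

Let $m$ be a multiple of $N_0$ and $N=(1+\theta)tm$. Take the direct sum of
$m$ copies of the data of \S2 for each $\omega$. From now on $\calp$, $K_j$,
$Y$, $\pi_j$ and $\iota$ denote these direct sums. The source of $\iota$ in
block $\omega$ is
\[
R^{tm}\oplus R^{(p-t)m}=(R^{tm}\oplus R^{\theta tm})\oplus R^{\theta N}
=R^N\oplus R^{\theta N}.
\]
With $\Psi$ from Proposition \ref{code} we can therefore define
\[
G_i:(R^N)^L\to Y=(R^{tm})^L,\qquad G_iw=\pi_i\,\iota(w,\Psi w),\qquad
0\le i\le k.
\]
Note that $G_0$ is a coordinate projection.

\begin{lemma}\label{key}
Under every specialization, every $W\le(F^N)^L$ with $\dim W\le\eta N$
satisfies $\dim\sum_{i=0}^kG_iW\ge(k-\e)\dim W$.
\end{lemma}

\begin{proof}
Let $V=\sum_iG_iW$, $a=\dim W$ and $b=\dim V$, and suppose $b<(k-\e)a$. Let
$\widehat W=\{\iota(w,\Psi w):w\in W\}$. By Lemma \ref{star}, the subspace
$U=\widehat W\oplus V$ satisfies
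\[
\sum_j\dim(U\cap K_j)\ge b+(k+2)a>2(a+b)+\e a\ge\sigma'(a+b).
\]
Choose $U'\le U$ of least dimension such that
\begin{equation}\label{bad}
\sum_j\dim(U'\cap K_j)>\sigma'\dim U' .
\end{equation}
Let $X$ be the dual space of $U'$, and $X_j$ the annihilator of $U'\cap K_j$.
A nonzero $Z\le X$ is the annihilator of a proper subspace $U''<U'$, and
\[
\dim(Z\cap X_j)=\dim Z-\dim(U'\cap K_j)+\dim(U''\cap K_j).
\]
Summing over $j$ and using the minimality of $U'$, we obtain \eqref{stable}.

Each of the $m$ coordinates in block $\omega$ is a linear map
$U'\to F[x]_{<p+t}$, that is, an element $\phi\in X[x]_{<p+t}$. By the
definition of $K_j$, we have $\phi(\alpha)\in X_j$ for
$\alpha\in A_j(\omega)$. The projection $U'_\omega$ of $U'$ to block $\omega$
has the same dimension as the span of the coefficients of these $m$
polynomials. Hence $\dim U'_\omega\le(p+t)h_\omega$. By Proposition
\ref{move} and \eqref{S},
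\[
\frac1L\sum_\omega\dim U'_\omega\le\frac\delta{k+2}\dim U' .
\]

Let $W'\le\widehat W$ be the image of $U'$ under the projection
$\calp\to K_\infty$ along $Y$. This projection and $\iota$ both act block by
block. So $\dim W'_\omega\le\dim U'_\omega$, and Proposition \ref{code} gives
$\frac1L\sum_\omega\dim W'_\omega\ge\delta\dim W'$. It follows that
$(k+2)\dim W'\le\dim U'$.

For $j\ne*$ we have $K_j\cap Y=0$, so $U'\cap K_j$ embeds in $W'$. Therefore
\[
\sum_j\dim(U'\cap K_j)\le\dim U'+(k+2)\dim W'\le2\dim U',
\]
which contradicts \eqref{bad}.
\end{proof}

\noindent{\bf 5.III. The maps over $\bbz$.} A $\bbz$-basis of $R$ turns the
$G_i$ into integer matrices $\bbz^{n_1}\to\bbz^{n_2}$, where
$n_1=(1+\theta)n_2$ and $n_2=c_0m/N_0$ for a constant integer $c_0$. We claim
that the conclusion of Lemma \ref{key} holds for these matrices over every
field $F$.

Extending scalars, we may assume that $F$ is algebraically closed. Then
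$R\otimes F$, being a finite dimensional quotient of $F[\xi]$, has a chain of
ideals with one dimensional quotients. On each quotient $R$ acts through a
specialization. The chain gives filtrations of $F^{n_1}$ and $F^{n_2}$ which
the $G_i$ respect, and the induced maps on the quotients are specializations
of the $G_i$. Let $W_\nu$ and $V_\nu$ be the graded pieces of $W$ and of
$V=\sum_iG_iW$. Then $V_\nu\supset\sum_iG_iW_\nu$ and $\dim W_\nu\le\dim W$.
Applying Lemma \ref{key} to each $W_\nu$ and summing proves the claim.

\medskip
\noindent{\bf 5.IV. Square matrices of every size.} Let $n\ge\kappa c_0$ and
take $m=N_0\lfloor n/c_0\rfloor$. Then $n_2\le n\le n_1$. Order the
coordinates so that $G_0$ is the projection onto the first $n_2$ of them. For
$1\le i\le k$ let $T_i$ be the composition
\[
\bbz^n\hookrightarrow\bbz^{n_1}\xrightarrow{\ G_i\ }\bbz^{n_2}
\hookrightarrow\bbz^n ,
\]
with both inclusions onto the initial coordinates. For $W\le F^n$, the
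projection of $W+\sum_{i\ge1}T_iW$ to the first $n_2$ coordinates is
$\sum_{i\ge0}G_iW$. It has dimension at least $(k-\e)\dim W$ when
$\dim W\le\eta N$, and $N/n$ is bounded below by a positive constant. After
decreasing $\eta$, this gives Theorem \ref{main} for $n\ge\kappa c_0$. We may
also take $\eta<1/(\kappa c_0)$, so that there is nothing to prove for
smaller $n$.

Only the maps $\psi_i$ and the number of copies depend on $n$. The rest is
linear algebra over the fixed ring $R$, so the matrices can be computed in
polynomial time. This completes the proof of Theorem \ref{main}. \qed

\section{Large subspaces}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $\e<1$. Choose $k_0\ge3$ with $k_0-1\ge(k_0+1)^{1-\e/2}$. By
Theorem \ref{main} there are $k_0$ matrices which expand subspaces of
dimension at most $\eta n$ by the factor $k_0-1$. There are at most
$(k_0+1)^\ell$ words of length at most $\ell$ in them. The images of $W$
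under these words span a space of dimension at least
$\min\{(k_0-1)^\ell\dim W,\ \eta n\}$.

By [BY] there are a constant $c>0$ and, for all large $n$, boundedly many
explicit $0$--$1$ matrices $B_i$ which form a $c$-dimension expander over
every field. If $\dim V\ge n/2$, then $Z=(V+\sum_iB_i^{\top}V)^\perp$
satisfies $Z+\sum_iB_iZ\le V^\perp$. So the transposes divide the codimension
of $V$ by at least $1+c$. Hence there is a bounded number $k_1$ of words in
the $B_i$ and $B_i^{\top}$, including the empty word, which take any subspace
of dimension at least $\eta n$ to dimension at least $(1-\e)n$.

Take the products of the two sets of words, with $\ell$ the largest integer
such that $k_1(k_0+1)^\ell\le k$. For large $k$ we have
$(k_0-1)^\ell\ge k^{1-\e}$, as required. For the boundedly many remaining $n$
use all the matrix units.
\end{proof}

\begin{remark}\label{sharp}
The constant $k$ in Theorem \ref{main} cannot be increased over any field.
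Build $W$ one vector at a time, adding a vector of $T_1W\setminus W$ whenever
there is one. At each stage $\dim(W+T_1W)\le\dim W+1$, so
$\dim(W+\sum_iT_iW)\le k\dim W+1$. Nor can $\e$ be removed. The pair
$(a,ka-1)$ satisfies \eqref{euler} for $\sqrt n\le a\le n/k$, so by [R] it
cannot be avoided over an algebraically closed field.
\end{remark}

\begin{rq}
One would like a common generalization of Theorems \ref{main} and
\ref{exact}. Are there explicit matrices over $\mathbb F_2$ which meet the
bound \eqref{euler} on $b$ up to a factor $1-\e$, for subspaces of all
dimensions? We have not been able to prove this. The matrices of \S5 will not
do: up to a correction of rank $O(\theta n)$ they are block diagonal with
bounded blocks, so some subspaces of dimension $n/2$ hardly expand. Even for
large $k$, we do not know whether $k^{1-\e}$ can be replaced by $(1-\e)k$ in
Corollary \ref{cor}.
\end{rq}

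\end{document}
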